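\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[round]{natbib}

\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bA}{\bm{A}}
\newcommand{\bB}{\bm{B}}
\newcommand{\bC}{\bm{C}}
\newcommand{\bD}{\bm{D}}
\newcommand{\bd}{\bm{d}}
\newcommand{\bO}{\bm{O}}
\newcommand{\bS}{\bm{S}}
\newcommand{\bT}{\bm{T}}
\newcommand{\bX}{\bm{X}}
\DeclareMathOperator{\pa}{pa}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rmk}[lem]{Remark}

\title{Entropy Constraints that Separate Classical from Quantum Marginalized DAGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a directed acyclic graph (DAG) with one latent vertex, and a linear inequality in the joint entropies of its observed variables, which holds whenever the latent vertex is a random variable but fails by one bit for an entangled state.
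The state spaces are unrestricted and there is no post-selection, so this settles the question of whether the classical and quantum entropy cones of a DAG can differ.
We then show that entanglement can increase the Shannon capacity of a multiple unicast network of noiseless classical links, and that the factor gained can be arbitrarily large.
The classical bounds come from freezing the values which some vertices pass to their children.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A DAG with latent variables restricts the distribution of the remaining variables, in ways that become very hard to describe as their state spaces grow.
A standard response is to keep only the joint entropies of the observed variables, and to look for linear inequalities that hold for all state spaces at once \citep{chaves:14}.
The same can be done when the latent vertices are quantum systems \citep{henson:14, chaves:15}.

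Many DAGs admit quantum distributions with no classical explanation; see \citet{khanna:25} for those with up to six vertices.
Whether the joint entropies can ever reveal this has been an open problem \citep{weilenmann:16, weilenmann:17}.
The entropic Bell inequalities of \citet{braunstein:88} do not answer it, because they rely on \emph{post-selection}: their terms are computed at particular values of the settings.
Without post-selection, the classical and quantum entropy cones are equal for the Bell DAG and for all line-like DAGs \citep{weilenmann:16}.
Searches using non-Shannon inequalities \citep{weilenmann:18} and Tsallis entropies \citep{vilasini:19} have not produced a separation.

The problem has an operational counterpart.
Entanglement does not raise the Shannon capacity of a single classical channel \citep{bennett:02}.
It can raise zero-error capacities \citep{leung:12}, and the capacities of interference and multiple access channels \citep{quek:17, leditzky:20}, but in those examples the transition law of the channel is built around a task at which entanglement is known to help.
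A network of noiseless links \citep{ahlswede:00} has no such law to design, since it is specified by a graph alone.
We know of no earlier network of this kind whose capacity is raised by entanglement.

In this paper we show that the two entropy cones can differ, and that entanglement can raise the capacity of a noiseless network by any prescribed factor.
One step in our proofs resembles the construction with which \citet{evans:12} generalized the instrumental inequality.
The children of some vertices are made to act on a fixed value in place of the true one; the resulting model has fewer edges, and coincides with the original when the true value is the fixed one.
We call this \emph{freezing}.
We apply it first to the inputs of a Bell experiment, and then to three messages in a network, where it exposes a Bell experiment that is not visible in the original graph.

Definitions are collected in \S\ref{sec:dags}.
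The entropy cones are separated in \S\ref{sec:carry}, and \S\ref{sec:net} treats networks.
Some examples follow in \S\ref{sec:exm} and a discussion in \S\ref{sec:discuss}; the three longer proofs are deferred to an appendix.

\section{Graphical Models}
\label{sec:dags}

Let $\G$ be a DAG with a single latent vertex $U$, which has no parents.
Each observed vertex $V$ is also a random variable with finitely many values; we place no bound on their number.
We write $\pa(V)$ for the \emph{observed} parents of $V$, and $\ch(U)$ for the children of $U$.

In a \emph{classical model} each observed variable satisfies an equation
\[
V = f_V(\pa(V), U, E_V),
\]
where $U$ and the errors $E_V$ are independent random variables on arbitrary spaces, and $f_V$ depends on $U$ only if $V \in \ch(U)$.

In a \emph{quantum model} each $V \in \ch(U)$ holds one part of a finite-dimensional state $\rho$.
For every value $\xi$ of $\pa(V)$ it has a measurement on that part, given by positive semidefinite operators $\Pi_V(v \mid \xi)$ whose sum over $v$ is the identity.
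The observed distribution is
\[
\tr\Big[\rho \bigotimes_{V \in \ch(U)} \Pi_V(v \mid \pa(V))\Big] \prod_{V \notin \ch(U)} p(v \mid \pa(V)).
\]

The \emph{entropy vector} of a distribution lists the Shannon entropy $H(\bA)$, in bits, of every set $\bA$ of observed variables.
Conditional entropies and conditional mutual informations are linear functions of this vector.
The \emph{entropy cones} $\Gamma_C(\G)$ and $\Gamma_Q(\G)$ are the closures of the sets of entropy vectors of classical and quantum models respectively, taken over all finite state spaces.

Consider a classical model, and an observed descendant $V$ of $U$.
Freezing the parents of $V$ at $\xi$ gives the variable $V^\xi = f_V(\xi, U, E_V)$.

\begin{lem} \label{lem:freeze}
Let $L$ be the list of all the variables $V^\xi$.
Then $L$ takes finitely many values, each observed descendant $V$ of $U$ is a function of $(\pa(V), L)$, and $L$ is independent of the vector of the other observed variables.
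\end{lem}

\begin{proof}
The list is finite, and $V = V^\xi$ on the event $\{\pa(V) = \xi\}$.
The other observed variables are functions of their own errors, which do not appear in $L$.
\end{proof}

Storing copies of $L$ in a diagonal state shows that $\Gamma_C(\G) \subseteq \Gamma_Q(\G)$.
Freezing at any one value makes sense in a quantum model too, which is why the instrumental inequality also holds there \citep{henson:14}.
What is special to the classical case is that all the frozen variables have a joint distribution \citep{fine:82}.

\section{The Carry Model}
\label{sec:carry}

From now on $(i,j,k)$ ranges over the cyclic shifts of $(1,2,3)$.
We write $\bX = (X_1, X_2, X_3)$, and similarly for other triples.
The \emph{carry model} is the DAG with the fourteen observed vertices in Table \ref{tab:carry}.
It describes four parties with inputs $X_1, X_2, X_3, Y$ and outputs $A_1, A_2, A_3, B$.
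The vertex $S_i$ summarizes the inputs of parties $j$ and $k$, and $T_i$ summarizes their inputs and outputs.

\begin{table}[ht]
\centering
\begin{tabular}{l|cccccc}
Vertex & $X_i$ & $Y$ & $S_i$ & $A_i$ & $B$ & $T_i$\\ \hline
Parents & none & $X_1, X_2, X_3$ & $X_j, X_k$ & $X_i, U$ & $Y, U$ & $X_j, A_j, X_k, A_k$
\end{tabular}
\caption{The carry model; $U$ is latent.}
\label{tab:carry}
\end{table}

Suppose for the moment that the $X_i$ are bits, and write $\oplus$ for addition modulo 2.
Put $Y = X_1 \oplus X_2 \oplus X_3$ and $S_i = X_j \oplus X_k$, and define the \emph{carry} $c$ by $X_1 + X_2 + X_3 = Y + 2c$.
Then
\begin{align}
c \;=\; X_1X_2 \oplus X_1X_3 \oplus X_2X_3 \;=\; X_jX_k \oplus X_i(X_i \oplus Y) \;=\; X_1 \oplus S_2S_3. \label{eqn:carry}
\end{align}
The only quantum fact we need is a form of the GHZ argument \citep{mermin:90}, which was applied to computing carries by \citet{buhrman:99}.

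\begin{lem} \label{lem:ghz}
Four parties who share the GHZ state $(|0000\rangle + |1111\rangle)/\sqrt{2}$, and who know $X_1, X_2, X_3$ and $Y$ respectively, can produce bits satisfying $A_1 \oplus A_2 \oplus A_3 \oplus B = c$ without communicating.
\end{lem}

\begin{proof}
Let $\omega = \sqrt{-1}$.
Party $i$ multiplies the basis vector $|1\rangle$ by $\omega^{X_i}$, and the fourth party multiplies it by $\omega^{-Y}$.
The state becomes $(|0000\rangle + (-1)^c|1111\rangle)/\sqrt{2}$.
Each party now measures in the basis $(|0\rangle + (-1)^a|1\rangle)/\sqrt{2}$, $a \in \{0,1\}$.
The amplitude of a joint outcome with parity $\pi$ is proportional to $1 + (-1)^{c+\pi}$.
\end{proof}

On the classical side we use the following inequality.

\begin{lem} \label{lem:core}
Any random variables $\bX, Y, \bS, \bT, L$ with finitely many values satisfy
\[
H(\bT \mid \bS, L) \leq \sum_{i=1}^3 \big\{ I(X_i ; S_i, T_i \mid L) + H(Y \mid X_i, S_i, L) + H(T_i \mid X_i, Y, L) \big\}.
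\]
\end{lem}

\begin{proof}
The left side is at most the sum over $i$ of
\[
H(T_i \mid S_i, L) = I(X_i ; T_i \mid S_i, L) + H(T_i \mid X_i, S_i, L).
\]
Here the first term is at most $I(X_i ; S_i, T_i \mid L)$, and the second is at most $H(Y \mid X_i, S_i, L) + H(T_i \mid X_i, Y, L)$.
\end{proof}

\begin{thm} \label{thm:cone}
Let $\G$ be the carry model.
Every classical model for $\G$ satisfies
\begin{align}
I(\bX ; \bT \mid \bS) \leq \sum_{i=1}^3 \big\{ H(Y \mid X_i, S_i) + H(T_i \mid X_i, A_i, Y, B) \big\}. \label{eqn:main}
\end{align}
There is a quantum model with binary observed variables in which the left side is one and the right side is zero.
Hence $\Gamma_C(\G) \neq \Gamma_Q(\G)$.
\end{thm}

\begin{proof}
Take a classical model, with $L$ as in Lemma \ref{lem:freeze}.
Since $L$ is independent of $(\bX, Y, \bS)$,
\[
I(\bX ; \bT \mid \bS) \leq I(\bX ; \bT, L \mid \bS) = I(\bX ; \bT \mid \bS, L) \leq H(\bT \mid \bS, L).
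\]
Now apply Lemma \ref{lem:core}.
The variable $T_i$ is a function of $(X_j, X_k, L)$, and $X_i$ is independent of $(X_j, X_k, S_i, L)$, so $I(X_i ; S_i, T_i \mid L) = 0$.
Next, $H(Y \mid X_i, S_i, L) \leq H(Y \mid X_i, S_i)$.
Lastly $A_i$ and $B$ are functions of $(X_i, Y, L)$, so $H(T_i \mid X_i, Y, L) \leq H(T_i \mid X_i, A_i, Y, B)$.
This proves (\ref{eqn:main}), which extends to $\Gamma_C(\G)$ by continuity.

For the quantum model, let the $X_i$ be independent fair bits, take $Y$ and $\bS$ as in (\ref{eqn:carry}), and obtain the $A_i$ and $B$ from Lemma \ref{lem:ghz}.
Put
\[
T_i = A_j \oplus A_k \oplus X_jX_k.
\]
Then $Y = X_i \oplus S_i$, and (\ref{eqn:carry}) gives $T_i = A_i \oplus B \oplus X_i(X_i \oplus Y)$.
The right side of (\ref{eqn:main}) therefore vanishes.
Also $T_1 \oplus T_2 \oplus T_3 = c = X_1 \oplus S_2S_3$, so $(\bS, \bT)$ determines $X_1$ and hence $\bX$.
Since $\bS$ is uniform on the four triples of even parity, the left side is $H(\bX \mid \bS) = 1$.
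\end{proof}

\begin{rmk}
Every term of (\ref{eqn:main}) is computed from the one joint distribution, and is unchanged if the values of any variable are relabelled.
In the classical model the variables $Y$, $S_i$ and $T_i$ may be arbitrary noisy functions of their parents.
\end{rmk}

\section{Network Models}
\label{sec:net}

A \emph{network} with $q$ sessions is a DAG with three kinds of observed vertex.
There are $q$ \emph{sources}, which have no parents.
Each source $W$ has its own \emph{sink} $\widehat{W}$, which has no children, and we write $\bO_W = \pa(\widehat{W})$.
The remaining observed vertices are \emph{relays}.
The latent vertex $U$ is a parent of every relay and sink.

A \emph{code of length $n$} is a model in which each relay takes at most $2^n$ values.
Classical codes thus have unlimited shared randomness, and quantum codes have unlimited shared entanglement; in both cases all communication is classical.
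Rates $(r_W)$ are \emph{achievable} if there are codes of length $n \to \infty$, with each $W$ uniform on $\lfloor n r_W \rfloor$ bits, for which the probability that some $\widehat{W}$ differs from $W$ tends to zero.
Let $C(\N)$ and $C^*(\N)$ be the suprema of the mean rate $q^{-1}\sum_W r_W$ achievable on the network $\N$ by classical and quantum codes respectively.

We call a code \emph{perfect} if it has length one, its sources are bits, and every sink is correct with probability one for all values of the sources.
Repeating a perfect quantum code gives every session rate one, so that $C^*(\N) \geq 1$.

\begin{rmk} \label{rmk:links}
To obtain a multiple unicast network in the usual sense, split each relay into a receiving half and a sending half joined by an edge, and make every edge between observed vertices a noiseless link carrying one bit per use.
A perfect code works unchanged on this network.
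Conversely, a classical block code for it gives a code in our sense: let each relay be the content of its middle link, and move the processing for every other link to the head of that link.
The separations below therefore hold for networks of unit capacity links.
\end{rmk}

Let $\N_1$ be the network in Table \ref{tab:net}.
It has twelve relays, and the seven sources $X_1, X_2, X_3$ and $M_1, \ldots, M_4$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
Vertex & Observed parents & Value in the quantum code\\ \hline
$S_2$ & $X_1, X_3$ & $X_1 \oplus X_3$\\
$S_3$ & $X_1, X_2$ & $X_1 \oplus X_2$\\
$S_1$ & $S_2, S_3$ & $S_2 \oplus S_3$\\
$Y$ & $X_3, S_3$ & $X_3 \oplus S_3$\\
$D_i$ & $X_i, M_i$ & $M_i \oplus A_i$\\
$Z$ & $D_1, D_2, D_3, Y$ & $D_1 \oplus D_2 \oplus D_3 \oplus B$\\
$T_i$ & $X_j, M_j, X_k, M_k$ & $M_j \oplus M_k \oplus X_jX_k$\\
$K$ & $S_1, Y, M_4$ & $S_1 \oplus Y \oplus M_4$\\ \hline
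$\widehat{X}_1$ & $K, M_4$ & $K \oplus M_4$\\
$\widehat{X}_2$ & $S_2, Y$ & $S_2 \oplus Y$\\
$\widehat{X}_3$ & $S_1, X_2$ & $S_1 \oplus X_2$\\
$\widehat{M}_i$ & $X_i, Y, Z, T_i$ & $Z \oplus T_i \oplus X_i(X_i \oplus Y)$\\
$\widehat{M}_4$ & $K, S_2, S_3, T_1, T_2, T_3$ & $K \oplus S_2S_3 \oplus T_1 \oplus T_2 \oplus T_3$
\end{tabular}
\caption{The relays and sinks of $\N_1$, with $i = 1,2,3$. The bits $A_i$ and $B$ are measurement outcomes, not vertices.}
\label{tab:net}
\end{table}

\begin{thm} \label{thm:net}
The network $\N_1$ has a perfect quantum code which uses one GHZ state, whereas $C(\N_1) \leq 20/21$.
\end{thm}

We first prepare the classical bound.
Say that the sources and relays form a \emph{functional system} with respect to a finite-valued variable $L$ if the sources and $L$ are mutually independent, and each relay is a function of its observed parents and $L$.
By Lemma \ref{lem:freeze}, every classical code gives such a system.

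All directed paths from $M_1, M_2, M_3$ to $Z$ pass through $\bD$, and so do all those from $\bX$ that avoid $Y$.
This is the set we freeze.

\begin{lem} \label{lem:slice}
In a functional system on $\N_1$, conditionally on the values of $L$ and $\bD$, the three pairs $(X_i, M_i)$ are independent and $Z$ is a function of $Y$.
\end{lem}

\begin{proof}
Fix the value of $L$, and freeze $\bD$ at $\bd$ in the equation for $Z$.
The resulting variable is a function of $Y$, and equals $Z$ on the event $\{\bD = \bd\}$.
This event is the intersection of three events, each involving just one of the independent pairs.
\end{proof}

In a code of rate close to one, we shall see that $M_i$ is nearly a function of $(X_i, D_i, L)$, and that $\bD$ reveals little about $\bX$.
So on each event $\{\bD = \bd\}$ the code behaves like a classical model for Table \ref{tab:carry}, with $M_i$ in place of $A_i$ and $Z$ in place of $B$.
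Applying Lemma \ref{lem:core} there gives the following result, which is proved in the appendix.

\begin{prop} \label{prop:bound}
There is a constant $\kappa$ with the following property.
If a functional system on $\N_1$ has $H(R \mid L) \leq h$ for every relay $R$, and $H(W \mid \bO_W, L) \leq \eta$ for every source $W$, then
\[
\sum_W H(W) \leq \tfrac{20}{3}\, h + \kappa \eta.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:net}]
For classical codes with vanishing error we may take $h = n$ and, by Fano's inequality, $\eta = o(n)$.
The seven rates therefore sum to at most $20/3$.

For the quantum code, give the four qubits to $D_1, D_2, D_3$ and $Z$, which obtain $A_1, A_2, A_3$ and $B$ as in Lemma \ref{lem:ghz}.
With the values in Table \ref{tab:net},
\[
Z = M_1 \oplus M_2 \oplus M_3 \oplus c, \qquad K = X_1 \oplus M_4, \qquad T_1 \oplus T_2 \oplus T_3 = c.
\]
Substituting these and using (\ref{eqn:carry}) shows that every sink is correct.
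\end{proof}

\begin{rmk}
The part of $\N_1$ involving $\bX$, $\bS$ and $Y$ is taken from the Fano network of \citet{dougherty:05}, and the part involving $\bT$ is modelled on their non-Fano network.
The relay $K$ is the device of \citet{dougherty:06} for avoiding a source with two sinks.
\citet{himbeeck:19} used the freezing of a message to relate the instrumental and Bell scenarios, and \citet{finkelstein:21} derived other entropy inequalities from Evans' construction.
\end{rmk}

\subsection{Unbounded Gaps}

We enlarge the gap by making each relay of $\N_1$ send its value through another network.
Let $\N$ have $q$ sessions, and list the relays of $\N_1$ in a topological order $R_1, \ldots, R_{12}$.
A \emph{line in direction $s$} is a set of $q$ points of $\{1, \ldots, q\}^{12}$ which differ only in coordinate $s$.
Define a network $\N'$ as follows.

\begin{enumerate}
\item For every point $v$ take a copy of $\N_1$.
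Replace its relay $R_s$ by two relays: $P_s^v$, which inherits the parents of $R_s$, and $Q_s^v$, which inherits its children.
\item For every $s$ and every line in direction $s$ take a copy of $\N$.
For each point $v$ on the line, identify source number $v_s$ of this copy with $P_s^v$, and the corresponding sink with $Q_s^v$.
\end{enumerate}

The sessions of $\N'$ are the $7q^{12}$ sessions of the copies of $\N_1$.
Let $\N_{t+1} = \N_t'$.

\begin{thm} \label{thm:gap}
For every $t \geq 1$ the network $\N_t$ has a perfect quantum code which uses only four-qubit GHZ states, whereas
\[
C(\N_t) \leq (20/21)^t.
\]
Its number $\nu_t$ of observed vertices satisfies $\log_2 \nu_t \leq 12^t$, and so
\[
C^*(\N_t) \geq (\log_2 \nu_t)^{\gamma}\, C(\N_t), \qquad \gamma = \frac{\log(21/20)}{\log 12}.
\]
\end{thm}

The proof is in the appendix.
Its main difficulty is that a classical code need not use a copy of $\N$ as $q$ separate links, and may instead mix the inputs together.
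The arrangement in lines ensures that, for any one copy of $\N_1$, such mixing amounts to independent noise at each relay.
That case is covered by the next lemma, also proved in the appendix.

\begin{lem} \label{lem:noisy}
Suppose the sources of $\N_1$ are independent, and each relay is a function of its observed parents and its own independent error.
Then
\[
\sum_W I(W ; \bO_W) \leq \tfrac{20}{3} \max_R I(R ; \pa(R)),
\]
where $R$ ranges over the relays.
\end{lem}

\begin{rmk}
Products of networks were used to amplify other gaps by \citet{blasiak:11} and \citet{braverman:17}; the latter also substitute one network for a bundle of links in copies of another.
Lemma \ref{lem:noisy} follows the principle of \citet{koetter:11} that a noisy link can be replaced by a noiseless one.
\end{rmk}

\section{Examples}
\label{sec:exm}

Inequality (\ref{eqn:main}) can hold with equality and with both sides positive.
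Take $\bX$, $Y$ and $\bS$ as in the quantum model, let $T_1 = X_2$, and make the other variables constant.
This model is classical, and each side equals one.

The violation of (\ref{eqn:main}) survives noise.
Suppose the GHZ state is replaced, with probability $1 - \lambda$, by the maximally mixed state.
The identity $T_1 \oplus T_2 \oplus T_3 = c$ holds whatever the outcomes $A_i$, so the left side is still one.
The parity in Lemma \ref{lem:ghz} is wrong with probability $(1-\lambda)/2$, so the right side is at most $3h_2((1-\lambda)/2)$, where $h_2$ is the binary entropy function.
Since $h_2(0.06) < 1/3$, there is a violation whenever $\lambda \geq 0.88$.

Finally, it is enough to share Bell pairs between the two ends of individual links.
Write $\N_t$ as a network of links, as in Remark \ref{rmk:links}.
For each GHZ state add a vertex with no incoming links, which has one link to each of the four parties and shares a Bell pair with each.
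This vertex measures its four qubits in the basis
\[
\big(|0, z\rangle + (-1)^b |1, \bar{z}\rangle\big)/\sqrt{2}, \qquad b \in \{0,1\}, \; z \in \{0,1\}^3,
\]
where $\bar{z}$ is the complement of $z$.
The parties are left holding the same basis vector.
The new vertex sends $b$ to the first party and one bit of $z$ to each of the others, and they recover the GHZ state by a phase flip and bit flips.
In a classical code the new vertices supply only shared randomness, so the bound $(20/21)^t$ is unaffected.

\section{Discussion}
\label{sec:discuss}

We have shown that the joint entropies of the observed variables can certify that a latent vertex is not classical.
They can also do so through quantities with a direct operational meaning, namely the rates of independent messages and the capacities of the links that carry them.
In particular, capacity bounds for classical networks can fail by an arbitrarily large factor once the nodes share entanglement, although no link has gained any capacity.

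We do not claim that our graphs are the smallest possible, and Theorem \ref{thm:cone} does not decide whether the two cones differ for the triangle studied by \citet{weilenmann:18}.
Nor do we know the exact value of $C(\N_1)$.
The gap in Theorem \ref{thm:gap} grows as a small power of the logarithm of the size of the network, and it would be interesting to know whether a power of the size itself is possible.

\appendix

\section{Proofs}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
All entropies and independence statements in this proof are conditional on $L$, which we omit from the notation.
The entropies of the sources are not changed by this.
Write $a \lesssim b$ if $a - b$ is at most an absolute constant times $\eta$, and say that $\bA$ \emph{determines} $\bB$ if $H(\bB \mid \bA) \lesssim 0$.
Thus $\bO_W$ determines $W$ for each source.
Put
\[
\alpha_i = h - H(X_i) \quad (i = 1,2,3), \qquad \beta_i = h - H(M_i) \quad (i = 1, \ldots, 4).
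\]

If $(\bA, \bC)$ determines $\bB$, and $\bC$ is independent of $(\bA, \bB)$, then $\bA$ determines $\bB$.
Apply this to the sinks $\widehat{M}_i$, $\widehat{X}_1$ and $\widehat{X}_2$, taking $\bC$ to be $(X_j, M_j, X_k, M_k)$, $M_4$ and $X_3$ respectively.
We find that
\begin{enumerate}
\item[(a)] $(X_i, D_i)$ determines $M_i$, for $i = 1,2,3$;
\item[(b)] $(S_1, Y)$ determines $X_1$;
\item[(c)] $(X_1, S_3)$ determines $X_2$.
\end{enumerate}
By (a), $H(X_i, D_i) \gtrsim H(X_i) + H(M_i)$, and hence
\begin{align}
H(\bX \mid \bD) = \sum_{i=1}^3 H(X_i \mid D_i) \gtrsim 3h - \sum_{i=1}^3 (\alpha_i + \beta_i). \label{eqn:lower}
\end{align}

We also use the following observation.
If $R$ is a relay and $(\bA, R)$ determines $W$, then
\begin{align}
H(R \mid \bA, W) &= H(R \mid \bA) + H(W \mid \bA, R) - H(W \mid \bA) \nonumber\\
&\lesssim h - H(W \mid \bA). \label{eqn:swap}
\end{align}
For the sinks $\widehat{X}_3$ and $\widehat{X}_1$ this gives
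\begin{align}
H(S_1 \mid X_2, X_3) \lesssim \alpha_3, \qquad H(K \mid M_4, X_1) \lesssim \alpha_1. \label{eqn:s1}
\end{align}
We now bound the three kinds of term in Lemma \ref{lem:core}, with $\bD$ added to the conditioning variable.

\emph{First terms.}
By Lemma \ref{lem:slice}, $X_i$ is independent of $(X_j, M_j, X_k, M_k)$ given $\bD$.
This vector fixes the value of $T_i$, and also that of $S_i$ when $i \neq 1$.
So $I(X_i ; S_i, T_i \mid \bD) = 0$ for $i = 2, 3$, while
\[
I(X_1 ; S_1, T_1 \mid \bD) \leq I(X_1 ; S_1 \mid X_2, M_2, X_3, M_3, \bD) \leq H(S_1 \mid X_2, X_3) \lesssim \alpha_3.
\]

\emph{Second terms.}
Dropping $\bD$ can only increase these.
We have $H(Y \mid X_3, S_3) = 0$.
Since $S_2$ is independent of $X_2$, applying (\ref{eqn:swap}) to the sink $\widehat{X}_2$ gives
\begin{align}
H(Y \mid X_2, S_2) \lesssim \alpha_2. \label{eqn:a2}
\end{align}
Next, $I(X_1 ; S_1) \leq I(X_1 ; S_1 \mid X_2, X_3) \lesssim \alpha_3$ by (\ref{eqn:s1}).
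So (b) and (\ref{eqn:swap}) give
\[
H(Y \mid X_1, S_1) \lesssim \alpha_1 + I(X_1 ; S_1) \lesssim \alpha_1 + \alpha_3.
\]

\emph{Third terms.}
By Lemma \ref{lem:slice} and (a), $(X_i, Y, \bD)$ determines $(Z, M_i)$.
Applying (\ref{eqn:swap}) to the sink $\widehat{M}_i$, and recalling that $Y$ is a function of $\bX$, we obtain
\begin{align*}
H(T_i \mid X_i, Y, \bD) &\lesssim H(T_i \mid X_i, Y, Z, M_i)\\
&\lesssim h - H(M_i \mid X_i, Y, Z) \leq \beta_i + I(M_i ; Z \mid \bX).
\end{align*}
The parents of $\widehat{M}_k$ are functions of $(\bX, M_i, M_j, Z)$, so $H(Z \mid \bX, M_i, M_j) \gtrsim H(M_k)$.
Therefore $I(M_i ; Z \mid \bX) \leq h - H(Z \mid \bX, M_i, M_j) \lesssim \beta_k$, and
\[
H(T_i \mid X_i, Y, \bD) \lesssim \beta_i + \beta_k.
\]

Adding all these bounds, Lemma \ref{lem:core} yields
\begin{align}
H(\bT \mid \bS, \bD) \lesssim \alpha_1 + \alpha_2 + 2\alpha_3 + 2(\beta_1 + \beta_2 + \beta_3). \label{eqn:tsd}
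\end{align}

The vector $(K, \bS, \bT)$ determines $M_4$, and hence $X_1$; it then determines $X_2$ by (c), and finally $X_3$.
Since $M_4$ is independent of $(\bX, \bS, \bT)$,
\begin{align}
H(\bX \mid \bS, \bT) = H(\bX, M_4 \mid \bS, \bT) - H(M_4) \lesssim H(K) - H(M_4) \leq \beta_4. \label{eqn:last}
\end{align}
Also $H(\bS) = H(S_2, S_3) \leq 2h$, so
\[
H(\bX \mid \bD) \leq 2h + H(\bT \mid \bS, \bD) + H(\bX \mid \bS, \bT).
\]
Substituting (\ref{eqn:lower}), (\ref{eqn:tsd}) and (\ref{eqn:last}) gives
\[
h \lesssim 2\alpha_1 + 2\alpha_2 + 3\alpha_3 + 3(\beta_1 + \beta_2 + \beta_3) + \beta_4.
\]
By (\ref{eqn:s1}), (\ref{eqn:a2}) and (\ref{eqn:last}), each of $\alpha_1$, $\alpha_2$ and $\beta_4$ is $\gtrsim 0$, so we may raise every coefficient to three.
Thus $h \lesssim 3\{7h - \sum_W H(W)\}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:noisy}]
We first show that every functional system on $\N_1$ satisfies
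\begin{align}
\sum_W I(W ; \bO_W \mid L) \leq \tfrac{20}{3} \max_R H(R \mid L). \label{eqn:mi}
\end{align}
For each source choose $0 \leq r_W < I(W ; \bO_W \mid L)$, or $r_W = 0$ if this information is zero.
Let $W'$ be a uniform message of $\lfloor m r_W \rfloor$ bits.
Take a random codebook which assigns to each value of $W'$ a word of $m$ independent draws from the law of $W$.
Let $L^m$ consist of $m$ independent copies of $L$, and take the messages, the codebooks and $L^m$ to be independent.
Run the system $m$ times, using the letters of the selected codewords as its sources.
These runs are independent, and each has the original law.

For each $W$, the pair $(\bO_W, L)$ is the output of a memoryless channel with input $W$ and mutual information $I(W ; \bO_W \mid L)$.
Its noise consists of $L$ and the letters of the other sources, and is independent of $W'$ and its codebook.
By the random coding proof of the channel coding theorem \citep[Chapter 7]{cover:06}, $W'$ can be recovered from the $m$ outputs and its codebook with error probability tending to zero.

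Let $L'$ consist of $L^m$ and all the codebooks.
The messages $W'$ and the blocks $R^m$ of relay values form a functional system with respect to $L'$.
It has $H(R^m \mid L') \leq H(R^m \mid L^m) = mH(R \mid L)$, and we may take $\eta = o(m)$ by Fano's inequality.
Proposition \ref{prop:bound} gives $\sum_W r_W \leq \frac{20}{3}\max_R H(R \mid L)$ as $m \to \infty$, which proves (\ref{eqn:mi}).

Now we use the strong functional representation lemma \citep[Theorem 1]{li:18}.
For finite-valued variables $(A, B)$, it provides a finite-valued $E$ independent of $A$, and a function $g$, such that $(A, g(A,E))$ has the law of $(A,B)$ and
\[
H(g(A,E) \mid E) \leq I(A;B) + \log_2(I(A;B) + 1) + 4.
\]
Take $m$ independent copies of the distribution in the statement, and apply this result to $(\pa(R)^m, R^m)$ for each relay, obtaining $E_R$ and $g_R$.
Choose the $E_R$ independent of each other and of the sources, and generate the relays in topological order by $R^m = g_R(\pa(R)^m, E_R)$.
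Each relay has the correct conditional law given the earlier variables, so the joint law is unchanged.

The result is a functional system with respect to $L = (E_R)_R$, and
\[
H(R^m \mid L) \leq H(R^m \mid E_R) \leq m I(R ; \pa(R)) + O(\log m).
\]
Since $L$ is independent of $W^m$, we also have $I(W^m ; \bO_W^m \mid L) \geq m I(W ; \bO_W)$.
Apply (\ref{eqn:mi}), divide by $m$, and let $m \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose $\N$ has a perfect quantum code.
Running it in each copy of $\N$, with separate entangled states, gives $Q_s^v = P_s^v$ for all $s$ and $v$.
Each copy of $\N_1$ can then run the code of Theorem \ref{thm:net}, so $\N'$ has a perfect quantum code.
By induction, so does every $\N_t$.

For a network $\N$ with $q$ sessions define
\[
\theta(\N) = \sup \frac{1}{qn} \sum_W I(W ; \bO_W),
\]
where the supremum is over all $n$, all independent finite-valued sources, and all codes of length $n$ in which each relay is a function of its observed parents.
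Any classical code becomes one of these on fixing a value of $L$ in Lemma \ref{lem:freeze}, and some value does not increase the error probability.
Fano's inequality then gives $C(\N) \leq \theta(\N)$.
Lemma \ref{lem:noisy} gives $\theta(\N_1) \leq 20/21$, so it suffices to prove that
\begin{align}
\theta(\N') \leq \tfrac{20}{21}\, \theta(\N). \label{eqn:step}
\end{align}

Take such a code of length $n$ on $\N'$.
For $0 \leq s \leq 12$, let $\F_s^v$ be the set of sources in those copies $u$ of $\N_1$ which agree with $v$ in all coordinates after the $s$th.
Thus $\F_0^v$ consists of the sources of copy $v$.
As $u$ ranges over the line through $v$ in direction $s$, the sets $\F_{s-1}^u$ partition $\F_s^v$.

We claim that $P_s^v$ is a function of $\F_{s-1}^v$, and $Q_s^v$ a function of $\F_s^v$.
This follows by induction on $s$.
Indeed $P_s^v$ is a function of $\F_0^v$ and $Q_1^v, \ldots, Q_{s-1}^v$, while $Q_s^v$ is a function of the variables $P_s^u$ on the line through $v$ in direction $s$.
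The claim has two consequences.

First, the $q$ inputs to each copy of $\N$ are independent.
Applying the definition of $\theta(\N)$ to the $q^{11}$ lines in direction $s$ gives
\begin{align}
\sum_v I(P_s^v ; Q_s^v) \leq q^{12}\, n\, \theta(\N). \label{eqn:lines}
\end{align}

Second, $Q_s^v$ is a function of $P_s^v$ and the sources in $\F_s^v \setminus \F_{s-1}^v$.
For fixed $v$ these twelve sets of sources are disjoint from each other and from $\F_0^v$, so they act as independent errors.
Hence $\F_0^v$ and $Q_1^v, \ldots, Q_{12}^v$ satisfy the hypothesis of Lemma \ref{lem:noisy}, with $Q_s^v$ in the role of $R_s$.
Moreover $I(R_s ; \pa(R_s)) = I(P_s^v ; Q_s^v)$ in this system, because $Q_s^v$ depends on those parents only through $P_s^v$.

Take independent versions of these $q^{12}$ systems, one for each $v$, and group corresponding variables into vectors.
The product again satisfies the hypothesis of Lemma \ref{lem:noisy}, and its mutual informations are the sums of those of the factors.
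With (\ref{eqn:lines}), the lemma gives
\[
\sum_W I(W ; \bO_W) \leq \tfrac{20}{3} \max_s \sum_v I(P_s^v ; Q_s^v) \leq \tfrac{20}{3}\, q^{12}\, n\, \theta(\N),
\]
where $W$ ranges over all the sources of $\N'$.
Dividing by $7q^{12}n$ proves (\ref{eqn:step}).

Lastly $\nu_1 = 26$.
If $\N_t$ has $q$ sessions then $q \leq \nu_t/2$, so
\[
\nu_{t+1} = 14q^{12} + 12q^{11}\nu_t \leq \nu_t^{12}.
\]
Hence $\log_2 \nu_t \leq 12^t$, and $(\log_2 \nu_t)^\gamma \leq (21/20)^t$.
\end{proof}

\end{document}
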